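\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\EE}{\mathbb E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\cV}{\mathcal V}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title[Beams and waves in negative curvature]{Collisionless beams and waves in negative curvature:\\ Quasilinear limit and saturation}
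\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a collisionless beam coupled, with strength $\eps$, to finitely many plasma waves on a closed manifold of negative curvature. We prove that on the time scale $\eps^{-2}$ this Hamiltonian system follows the \emph{self-consistent quasilinear equations}, with an error $O(\eps^{1-\kappa})$ for each $\kappa>0$. No noise, collisions or random phases are used. If the limit solution is damped, the approximation holds \emph{for all times}. For one wave and a generic unstable beam we also describe the \emph{saturation of the instability}: an arbitrarily small seed grows to order one and then dies out, leaving the beam in a new equilibrium.
\end{abstract}
\maketitle

\section{Introduction}
A tenuous beam crossing a plasma amplifies some of the plasma waves, and the waves in turn scatter the beam. The standard description of this exchange is the quasilinear theory of Vedenov, Velikhov and Sagdeev \cite{VVS} and of Drummond and Pines \cite{DP}. The averaged distribution of the particles solves a diffusion equation whose coefficient is quadratic in the wave amplitudes, while each wave grows or decays at the Landau rate of the current distribution. This is an irreversible description of a reversible system, and its validity has been debated for decades \cite{LP,EBEZD,CS}. Much of the debate concerns the \emph{wave--particle model}, in which the waves are harmonic oscillators driven by the beam \cite{OWM,FE,EBEZD}.

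Diffusion limits have been proved when the field is random and prescribed \cite{KP,PV,BB1}. The derivation from deterministic, self-consistent dynamics has remained open. Bardos and Besse \cite{BB1,BB2} discuss this problem on the flat torus, where they find obstructions to a nonzero limiting diffusion. A related problem is the fate of an unstable plasma. Landau damping \cite{MV} describes the solutions near a stable equilibrium. Instability theorems such as \cite{GS} show that solutions leave an unstable equilibrium, but do not say where they go.

It has long been expected that chaos in the free motion can play the role of randomness. Formal arguments give energy diffusion for driven chaotic systems \cite{Ott,HJ} and friction for a degree of freedom coupled to a chaotic bath \cite{Jar,MA}. On the rigorous side, Dolgopyat \cite{Do04,Do05} developed linear response and averaging for partially hyperbolic systems, and Dolgopyat and Liverani \cite{DL} derived a diffusion for the energies of finitely many weakly coupled geodesic flows. The closest work to ours is that of Chaubet, Han-Kwan and Rivi\`ere \cite{CHR}. They prove exponential relaxation for the Vlasov equation with a smooth kernel on an Anosov manifold, for small data supported away from zero velocity. In their regime the time integral of the force is small, so the final state is close to that of free transport.

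In this work we derive the quasilinear equations from the wave--particle model on any closed manifold of negative curvature (Theorem \ref{thm:limit}). Here the force acts for a time $\eps^{-2}$, its size integrates to order $\eps^{-1}$, and the beam changes by order one. When the limit solution is damped, the approximation is uniform in time and the Hamiltonian system converges to an equilibrium (Theorem \ref{thm:global}). For one wave we follow an instability from an arbitrarily small seed to its final state (Theorem \ref{thm:sat}). To our knowledge these are the first such results for a deterministic collisionless model. The geometry is essential, and we make no claim about the flat torus.

As in the theory of globally coupled maps \cite{Ke,BLS}, we first treat the field as a given time dependent perturbation and obtain estimates that are uniform in it. We use standard pairs \cite{Do04,Do05}, and a version of the norms of Gou\"ezel and Liverani \cite{GL} on the whole cotangent bundle. As in \cite{GL,BLS}, norms of higher order absorb the derivatives lost in perturbing the dynamics. The main estimate is a linear response formula, valid for all times, whose error is small relative to the \emph{current} size of the waves. Hyperbolicity degenerates at zero velocity, and we keep the particles away from there with an adiabatic invariant.

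In section \ref{sec:model} we describe the model, state the results, outline the argument and give examples. Section \ref{sec:proofs} contains the proofs. Appendix \ref{app:discs} treats the evolution of unstable discs, Appendix \ref{app:slow} the adiabatic invariant, and Appendix \ref{app:ql} the solvability of the limit equations.

\section{The model and the main results}\label{sec:model}
\subsection{The free motion}\ \\
Let $M$ be a closed connected smooth Riemannian manifold of dimension $d\ge2$ and negative sectional curvature. For $(x,\xi)\in T^*M$ set
\[
v=|\xi|,\qquad E=v^2/2,\qquad r=\log v .
\]
We identify $\{v>0\}$ with the cylinder $\cP=\Sigma\times\RR$ of points $(z,r)$, where $\Sigma=\{v=1\}$, and give it a product metric. All $C^k$ norms on $\cP$ refer to this metric, and $C_b^\infty$ is the space of functions that are bounded with all their derivatives. Functions of $E$ are also regarded as functions of $r$, and their norms are computed in $r$.

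Let $dz$ be the Liouville probability measure on $\Sigma$. We normalise the Liouville measure on $T^*M$ as $\sigma\,dz\,dE$, where $\sigma=v^{d-2}$, and write $\la f,g\ra$ for the integral of $fg$. The same bracket denotes the integral of a function against a measure. Define
\[
\Pi g(r)=\int_\Sigma g(z,r)\,dz,\qquad \Div u=\sigma^{-1}\partial_E(\sigma u)=v^{-2}(\partial_r+d-2)u .
\]
Let $\{h,\cdot\}=\partial_\xi h\,\partial_x-\partial_xh\,\partial_\xi$ and $X=\{E,\cdot\}$. Call $\phi_t$ the flow of $X$, that is, the geodesic flow, and set $P_tg=g\circ\phi_t$. On $\Sigma$ this is a contact Anosov flow. By Liverani's theorem \cite{Li}, there are $C,c>0$ such that
\begin{equation}\label{eq:mix}
\Big|\int_\Sigma h\,P_tg\,dz\Big|\le Ce^{-c|t|}\|g\|_{C^1}\|h\|_{C^1}\qquad\text{whenever }\int_\Sigma g\,dz=0 .
\end{equation}

\subsection{The coupled system and its motivation}\ \\
Fix nonzero functions $\psi_1,\dots,\psi_N\in C^\infty(M,\RR)$ of zero mean, frequencies $\omega_1,\dots,\omega_N>0$, not necessarily distinct, and $w\in\RR$. Let $Y_j=\{\psi_j,\cdot\}$. We study the system
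\begin{equation}\label{eq:system}
\begin{split}
&\partial_tf_t+Xf_t+\eps\sum_j\tilde q_j(t)\,Y_jf_t=0,\qquad \tilde q_j=q_j+w\eps\rho_j,\\
&\ddot q_j+\omega_j^2q_j=-\eps\rho_j,\qquad \rho_j(t)=\la f_t,\psi_j\ra .
\end{split}
\end{equation}
The initial beam $f_0\in C_c^\infty(\cP)$ is a probability density independent of $\eps$.

To see where \eqref{eq:system} comes from, let a beam of density $\eps^2\rho$ cross a cold plasma with linearised density perturbation $n$. Up to neutralising constants, the potential satisfies $-\Delta V=n+\eps^2\rho$, and $\partial_t^2n=\Delta V$. Take for $\psi_j$ eigenfunctions of $\Delta$ that are orthonormal for the Dirichlet form, set $\eps q_j=\int n\psi_j$, and keep $N$ modes of $V$. The result is \eqref{eq:system} with $\omega_j=1$ and $w=1$. Dropping the space charge of the beam gives $w=0$, the usual wave--particle model \cite{FE}.

The $\rho_j$ are bounded and depend on the past of $\tilde q$ in a locally Lipschitz way. Picard iteration therefore gives a unique global solution, and $f_t=f_0\circ\Phi_t^{-1}$ for a smooth Hamiltonian evolution $\Phi_t$. Introduce the amplitudes $a_j=\frac12e^{i\omega_jt}(q_j+i\dot q_j/\omega_j)$, so that
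\begin{equation}\label{eq:adot}
q_j=2\re(a_je^{-i\omega_jt}),\qquad \dot a_j=-\frac{i\eps}{2\omega_j}e^{i\omega_jt}\rho_j .
\end{equation}
The energy $\la f_t,E\ra+\sum_j(2\omega_j^2|a_j|^2+\eps q_j\rho_j+\frac w2\eps^2\rho_j^2)$ is conserved. Hence $a$ and $\tilde q$ are bounded, uniformly in $t$, in $\eps\le1$ and in bounded sets of $a(0)$.

Let $\mu_t=(\Pi f_t)\,\sigma\,dE$ be the energy distribution of the beam. We compare such measures in the norm
\[
\|\mu\|=\sup\{|\la\mu,u\ra|\;:\;u\in C_b^\infty(\RR),\ \|u\|_{C^5}\le1\}.
\]

\subsection{The quasilinear equations}\ \\
Let $\cC_{jk}(s)=\int_\Sigma\psi_k\,P_s\psi_j\,dz$. By reversibility the matrix $\cC(s)$ is symmetric and even in $s$. By \eqref{eq:mix} all its derivatives decay exponentially. Thus its Fourier transform $\widehat\cC$ is real analytic, and it is nonnegative definite by Bochner's theorem. Set
\begin{equation}\label{eq:KS}
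K(\omega,E)=\int_0^\infty e^{i\omega s/v}\cC'(s)\,ds,\qquad S(\omega,E)=\frac1v\,\widehat\cC\Big(\frac\omega v\Big)=-\frac2\omega\im K(\omega,E).
\end{equation}
For a probability measure $\nu$ on $\{E>0\}$ and $\alpha\in\CC^N$ define
\[
\begin{split}
&A_{jk}(\nu)=-\frac i{2\omega_j}\la\nu,\Div K_{jk}(\omega_j,\cdot)\ra\ \text{ if }\omega_j=\omega_k,\qquad A_{jk}(\nu)=0\ \text{ otherwise},\\
&\cD_\alpha=\sum_{\omega_j=\omega_k}\omega_j^2\,\bar\alpha_j\alpha_kS_{jk}(\omega_j,\cdot)\ge0,\qquad L_\alpha u=\Div(\cD_\alpha\partial_Eu).
\end{split}
\]
The quasilinear equations, in the slow time $\tau=\eps^2t$, are
\begin{equation}\label{eq:QL}
\frac d{d\tau}\alpha_\tau=A(\nu_\tau)\alpha_\tau,\qquad \frac d{d\tau}\la\nu_\tau,u\ra=\la\nu_\tau,L_{\alpha_\tau}u\ra\quad\text{for all }u\in C_b^\infty(\RR),
\end{equation}
with $\alpha_0=a(0)$ and $\nu_0=\mu_0$. They have a unique global solution (Lemma \ref{lem:ql}).

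\begin{remark}
Suppose the frequencies are distinct, and write $\nu_\tau=F\sigma\,dE$ and $S_j=S_{jj}(\omega_j,\cdot)$. Then \eqref{eq:QL} gives, in weak form,
\[
\partial_\tau F=\frac1\sigma\partial_E\Big(\sigma\sum_j\omega_j^2|\alpha_j|^2S_j\,\partial_EF\Big),\qquad
\frac d{d\tau}|\alpha_j|^2=\frac{|\alpha_j|^2}2\int S_j\,\partial_EF\,\sigma\,dE .
\]
These are the equations of \cite{VVS,DP}, with the resonance $\delta(\omega-k\cdot\xi)$ replaced by the power spectrum of the mode along geodesics.
\end{remark}

\subsection{Statement of the results}\ \\
Our first result needs no smallness or stability assumption on the data.

\begin{theorem}\label{thm:limit}
Fix $f_0$, $a(0)$, $\kappa>0$ and $\tau_*<\infty$. There are $\eps_0,C>0$ such that, for all $0<\eps<\eps_0$, $0\le t\le\tau_*\eps^{-2}$ and $g\in C_b^\infty(\cP)$,
\begin{align}
|a(t)-\alpha_{\eps^2t}|+\|\mu_t-\nu_{\eps^2t}\|&\le C\eps^{1-\kappa},\label{eq:main1}\\
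|\la f_t,g\ra-\la\nu_{\eps^2t},\Pi g\ra|&\le C(\eps^{1-\kappa}+e^{-t/C})\|g\|_{C^5}.\label{eq:main2}
\end{align}
\end{theorem}

Since $f_t\le\|f_0\|_\infty$, letting $\eps\to0$ shows that
\begin{equation}\label{eq:density}
\nu_\tau\le\|f_0\|_\infty\,\sigma\,dE\qquad\text{for all }\tau\ge0.
\end{equation}

\begin{definition}\label{def:damped}
Let $U(\tau,\tau')$ be the propagator of the linear equation with matrix $A(\nu_\tau)$. We call the solution of \eqref{eq:QL} damped if there are $C_0,\gamma>0$ such that
\begin{equation}\label{eq:damped}
\|U(\tau,\tau')\|\le C_0e^{-2\gamma(\tau-\tau')}\qquad\text{for all }\tau\ge\tau'\ge0 .
\end{equation}
\end{definition}

This holds if $A(\nu_\tau)$ tends to a matrix whose eigenvalues have negative real part, that is, if the final state is linearly stable. The initial state may be unstable.

\begin{theorem}\label{thm:global}
If the solution of \eqref{eq:QL} is damped, then Theorem \ref{thm:limit} holds with $\tau_*=\infty$. Moreover, for each $\eps<\eps_0$ there is a bounded probability density $F_\infty(E)$, depending on $\eps$, such that for all $t\ge0$
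\[
|a(t)|\le Ce^{-\gamma\eps^2t},\qquad |\la f_t-F_\infty,g\ra|\le C_\eps e^{-\gamma\eps^2t}\|g\|_{C^4}.
\]
\end{theorem}

\subsection{A more detailed result for one wave}\ \\
Let $N=1$ and drop the indices. The energy of the wave is $I(t)=2\omega^2|a(t)|^2$. Let $L=\Div(S\partial_E\,\cdot)$, let $\nu^s$ solve $\frac d{ds}\la\nu^s,u\ra=\la\nu^s,Lu\ra$ with $\nu^0=\mu_0$, and set
\[
G(s)=\la\nu^s,E\ra-\la\nu^0,E\ra .
\]
By Lemma \ref{lem:ql}, $G$ is smooth and
\begin{equation}\label{eq:Gprime}
G'(s)=\la\nu^s,\Div S\ra=-4\re A(\nu^s).
\end{equation}
Thus $G'(0)<0$ means that the beam amplifies the wave. As $\widehat\cC$ is analytic and not identically zero, $S>0$ for large $E$. Let $E_*$ be the largest zero of $S$, with $E_*=0$ if there is none.

\begin{theorem}\label{thm:sat}
Let $N=1$ and $\mu_0(\{E>E_*\})>0$. Then $\sup G=\infty$, and the following holds.
\begin{itemize}
\item[(i)] For almost every $a(0)\in\CC$ the solution of \eqref{eq:QL} is damped.
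\item[(ii)] Let $f_0$ be a function of $E$ with $G'(0)<0$. Call $s_*$ the first positive zero of $G$ and assume $G'(s_*)>0$. For each $\kappa>0$ there are $\eps_0,C>0$ such that, if $0<\eps<\eps_0$ and $0<I(0)<\eps_0$, then $a(t)\to0$ exponentially fast, $f_t$ converges weakly to a density $F_\infty(E)$, and
\[
\Big|\sup_{t\ge0}I(t)-\max_{[0,s_*]}|G|\Big|+\|F_\infty\,\sigma\,dE-\nu^{s_*}\|\le C\big(\eps^{1-\kappa}+I(0)\big).
\]
\item[(iii)] Among the beams $f_0(E)$ with $\mu_0(\{E>E_*\})>0$ and $G'(0)<0$, the condition $G'(s_*)>0$ is open and dense for the $L^1$ distance.
\end{itemize}
\end{theorem}

\begin{remark}
In (ii) there is no relation between $\eps$ and $I(0)$. So, for fixed small $\eps$, every sufficiently small seed wave drives the equilibrium $f_0$ to nearly the same final state. By \eqref{eq:Gprime} this state damps the wave, and its distance from the initial one is of order one.
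\end{remark}

The proof goes as follows. While no particle is too slow, $f_t$ is a superposition of smooth measures on unstable discs, uniformly in time. This is the only hyperbolic estimate needed for the coupled dynamics. For the free flow we show that $P_tg$ and its derivatives decay exponentially when integrated on such discs, if $\Pi g=0$. Two applications of Duhamel's formula then give the response of the beam to the waves. The response bounds $\dot a$, which shows that no particle becomes too slow. Finally we average out the oscillating terms and compare with \eqref{eq:QL}.

\subsection{Examples}\ \\
The first example is unstable and the second is always damped.

\begin{example}
Let $d=2$ and $N=1$. Then $\sigma=1$ and $S=\omega^{-1}y\,\widehat\cC(y)$ with $y=\omega/v$. Since $\widehat\cC$ is analytic, nonnegative and not identically zero, $y\,\widehat\cC(y)$ has positive derivative for small $y>0$. Hence $\Div S<0$ for large $E$. So, on any negatively curved surface and for any wave, every sufficiently fast beam $f_0(E)$ has $G'(0)<0$. Theorem \ref{thm:sat}(ii) applies to a generic unstable beam.
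\end{example}

\begin{example}
Let $M$ be a hyperbolic $3$-manifold and let $\psi_1,\dots,\psi_N$ be orthogonal eigenfunctions of $-\Delta$, with eigenvalues $1+\ell_j^2>0$. By the mean value property $\cC$ is diagonal, and
\[
\frac{\cC_{jj}(s)}{\cC_{jj}(0)}=\frac{\sin\ell_js}{\ell_j\sinh s},\qquad
\frac{\widehat\cC_{jj}(y)}{\cC_{jj}(0)}=\frac{\pi\sinh\pi\ell_j}{\ell_j(\cosh\pi\ell_j+\cosh\pi y)},
\]
understood as limits if $\ell_j=0$. Since $\sigma S_j=\widehat\cC_{jj}(\omega_j/v)$, we have $\Div S_j>0$ everywhere. By \eqref{eq:density} and conservation of energy (Lemma \ref{lem:ql}), all the $\nu_\tau$ give mass at least $1/2$ to one compact subset of $\{E>0\}$. Hence $\re A_{jj}(\nu_\tau)\le-c<0$, and Theorem \ref{thm:global} applies to all initial data.
\end{example}

\section{Proofs}\label{sec:proofs}
\subsection{Unstable discs and anisotropic norms}\ \\
The translation by $r_0$ in the variable $r$ is an isometry of $\cP$. It pulls $X$ back to $e^{r_0}X$ and $Y_j$ back to $e^{-r_0}Y_j$. We refer to this as \emph{scaling}. Let $\EE^u$ be the unstable bundle of the flow on $\Sigma$, and let $\EE^{cs}$ be the sum of the stable bundle, $\RR X$ and $\RR\partial_r$. The splitting $T\cP=\EE^u\oplus\EE^{cs}$ is continuous, and invariant under $\phi_t$ and under translations. Since $D\phi_t\,\partial_r=\partial_r+tX$, for $t\ge0$ we have
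\begin{equation}\label{eq:ph}
\|(D\phi_t|_{\EE^u})^{-1}\|\le Ce^{-cvt},\qquad\|D\phi_t|_{\EE^{cs}}\|\le C(1+vt).
\end{equation}

The next definitions involve a large constant $T_0$ and small constants $\varrho,\delta_*$, which are fixed in Appendix \ref{app:discs} and depend only on $M$. For $p\in\cP$ let $\Psi_p(x,y)=\exp_p(\varrho(x+y))$, with $x\in\EE^u_p$ and $y\in\EE_p^{cs}$. A \emph{disc} centred at $p$ is a set
\[
W=\{\Psi_p(x,\chi(x)):|x|<1\},\qquad\chi(0)=0,\quad\|D^l\chi\|\le1\ \text{ for }1\le l\le10,
\]
with $\chi$ smooth. We write $W(b)$ for the part with $|x|<b$. Norms of functions on $W$ are computed in $x$, and integrals are taken with respect to the Riemannian volume. A \emph{test function} on $W$ is an element of $C_c^\infty(W(1/2))$. The \emph{normal component} of a vector with coordinates $(\dot x,\dot y)$ at a point of $W$ is $\dot y-D\chi\,\dot x$.

A \emph{step} at $p$ is a smooth map on the unit ball around $p$ which is $\delta_*$-close in $C^{10}$ to $\phi_t$, for some $t$ with $T_0\le v(p)t\le3T_0$. A diffeomorphism $\Phi$, defined near a disc $W$, is \emph{admissible on $W$} if for each $p\in W$ it is a composition of one or more steps, the first at $p$ and the others at the successive images of $p$. Set $T_1=e^3T_0$. For $t\ge T_1$ the map $\phi_t$ is admissible on all discs in $\{|r|\le3\}$, with at most $Ct$ steps.

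Fix a finite set $\cV\ni\partial_r$ of smooth translation invariant vector fields spanning $T\cP$. The following lemma is proved in Appendix \ref{app:discs}.

\begin{lemma}\label{lem:discs}
There is $C>0$ with the following properties.
\begin{itemize}
\item[(a)] For $h\in C^\infty(\Sigma)$ and $r\in\RR$, the functional $g\mapsto\int_\Sigma g(z,r)h(z)\,dz$ is an integral of functionals $g\mapsto\int_W\zeta g$ against a measure of mass at most $C\|h\|_{C^4}$. Here the $W$ are discs in $\Sigma\times\{r\}$ and the $\zeta$ are test functions with $\|\zeta\|_{C^4}\le1$.
\item[(b)] Let $\Phi$ be admissible on $W$ and let $\zeta$ be a test function. There are discs $W_i\subset\Phi(W)$ and test functions $\zeta_i$ such that, for all $g$ and all $0\le q\le4$,
\[
\int_W\zeta\;g\circ\Phi=\sum_i\int_{W_i}\zeta_i\,g,\qquad\sum_i\|\zeta_i\|_{C^q}\le C\|\zeta\|_{C^q}.
\]
\item[(c)] If, in (b), $W\subset\{|r|\le3\}$ and $\Phi=\phi_t$ with $t\ge T_1$, then for $Z\in\cV$ the normal component of $(\phi_t)_*Z$ on $W_i$ has $C^4$ norm at most $C(1+t)^9$.
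\end{itemize}
\end{lemma}

For smooth $g$ and $0\le q,k\le4$ define
\[
[g]_q=\sup_W\sup_{\|\zeta\|_{C^q}\le1}\Big|\int_W\zeta g\Big|,\qquad
\|g\|_k=\sum_{l=0}^k\ \max_{Z_1,\dots,Z_l\in\cV}[Z_1\cdots Z_lg]_{4-k+l},
\]
where $\zeta$ runs over test functions. In particular $\|g\|_0=[g]_4$. For a vector field $Z$ with bounded derivatives on $\supp g$ we have
\begin{equation}\label{eq:basic}
\|g\|_{k-1}\le\|g\|_k\le C\|g\|_{C^k},\quad\|Zg\|_{k-1}\le C_Z\|g\|_k,\quad\|\Pi g\|_{C^k}\le C\|g\|_k .
\end{equation}
The last inequality follows from Lemma \ref{lem:discs}(a) and $\partial_r\Pi=\Pi\partial_r$. The others are immediate.

\subsection{Decay for the free flow}\ \\
We begin with a Lasota--Yorke argument, in the manner of \cite{GL}.

\begin{lemma}\label{lem:growth}
For each $\theta>0$ there is $C_\theta$ such that $\|P_tg\|_k\le C_\theta e^{\theta t}\|g\|_k$ for all $t\ge T_1$, $k\le4$ and smooth $g$ supported in $\{|r|\le2\}$.
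\end{lemma}

\begin{proof}
Call $N_l(g)$ the $l$-th term of $\|g\|_k$ and let $q=4-k+l$. Only discs $W\subset\{|r|\le3\}$ matter. By Lemma \ref{lem:discs}(b),
\[
\int_W\zeta\,Z_1\cdots Z_lP_tg=\sum_i\int_{W_i}\zeta_i\,\tilde Z_1\cdots\tilde Z_lg,\qquad\tilde Z=(\phi_t)_*Z .
\]
Near $W_i$ replace the coordinate $y$ by $y-\chi(x)$, so that $W_i=\{y=0\}$, and write
\[
\tilde Z_1\cdots\tilde Z_l=\sum_{|\mathbf m|+|\mathbf n|\le l}c_{\mathbf m\mathbf n}\,\partial_x^{\mathbf m}\partial_y^{\mathbf n}.
\]
On $W_i$ all the coefficients have $C^4$ norm at most $C_t$, with $C_t$ locally bounded in $t$. Those with $|\mathbf n|=l$ are sums of products of $l$ normal components. By Lemma \ref{lem:discs}(c), their $C^4$ norm is at most $C(1+t)^{36}$.

Integrate $\partial_x^{\mathbf m}$ by parts. This leaves $\partial_y^{\mathbf n}g$ against a test function controlled in $C^{q-|\mathbf m|}$, and $q-|\mathbf m|\ge4-k+|\mathbf n|$. Moreover, $\partial_y^{\mathbf n}$ is a combination of products of at most $|\mathbf n|$ fields of $\cV$, with uniformly smooth coefficients. Summing over $i$, we get
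\[
N_l(P_tg)\le C(1+t)^{36}N_l(g)+C_t\sum_{l'<l}N_{l'}(g).
\]
Choose $t_0\ge T_1$ with $C(1+t_0)^{36}<e^{\theta t_0}$. At $t=t_0$ the matrix of this triangular system has spectral radius smaller than $e^{\theta t_0}$. Write $t=nt_0+t'$ with $t'\in[T_1,T_1+t_0]$ and iterate.
\end{proof}

\begin{lemma}\label{lem:decay}
There are $C,c>0$ such that $\|P_tg\|_{k-1}\le Ce^{-ct}\|g\|_k$ for all $t\ge T_1$, $1\le k\le4$ and smooth $g$ supported in $\{|r|\le1\}$ with $\Pi g=0$.
\end{lemma}

\begin{proof}
For $y\in\RR^{\cV}$ let $\Theta_y$ be the time one map of $Z_y=\sum_{Z\in\cV}y_ZZ$. Fix a smooth compactly supported probability density $\vartheta$ and, for small $\eta>0$, set $\cM_\eta h=\int h\circ\Theta_{\eta y}\,\vartheta(y)\,dy$. These operators are uniformly bounded on $C^k$. As $\cV$ spans, $y\mapsto\Theta_y(p)$ is a submersion near $0$. Hence $\cM_\eta$ has a smooth kernel whose derivatives up to order $8$ are $O(\eta^{-n})$, for a fixed $n$. By Lemma \ref{lem:discs}(a),
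\begin{equation}\label{eq:moll1}
\|\cM_\eta h\|_{C^4}\le C\eta^{-n}\|h\|_0 .
\end{equation}
Next, $h\circ\Theta_{\eta y}-h=\int_0^\eta(Z_yh)\circ\Theta_{\theta y}\,d\theta$. For small $\eta$ the maps $\Theta_{\theta y}\circ\phi_{T_1}$ are admissible and uniformly smooth on $\{|r|\le3\}$. The chain rule and Lemma \ref{lem:discs}(b) give, for $h$ supported in $\{|r|\le2\}$,
\begin{equation}\label{eq:moll2}
\|P_{T_1}(1-\cM_\eta)h\|_{k-1}\le C\eta\|h\|_k .
\end{equation}

By Lemma \ref{lem:growth} we may assume that $t$ is large. Put $t'=t-T_1$ and $\eta'=\eta^{n+1}$, and write
\[
P_tg=P_{t'}P_{T_1}(1-\cM_\eta)g+P_{T_1}(1-\cM_{\eta'})P_{t'}\cM_\eta g+P_{T_1}\cM_{\eta'}P_{t'}\cM_\eta g .
\]
By \eqref{eq:moll1}, \eqref{eq:moll2} and Lemma \ref{lem:growth}, the first two terms have $\|\cdot\|_{k-1}$ norm at most $C_\theta\eta e^{\theta t}\|g\|_k$. In the third we split $\cM_\eta g$ in two. The part $\Pi\cM_\eta g=-\Pi P_{T_1}(1-\cM_\eta)g$ is fixed by $P_{t'}$, and its $C^{k-1}$ norm is at most $C\eta\|g\|_k$. For the other part, \eqref{eq:mix} on each level of $r$ gives
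\[
\|\cM_{\eta'}P_{t'}(1-\Pi)\cM_\eta g\|_{C^4}\le C(\eta\eta')^{-n}e^{-c_0t}\|g\|_0
\]
for some $c_0>0$. Take $\eta=e^{-c_1t}$ with $c_1=c_0/(n+1)^2$, and $\theta=c_1/2$.
\end{proof}

We will use the decay in the following form.

\begin{proposition}\label{prop:decay}
There are $C,c>0$ with the following property. Let $v_0\in(0,1)$ and $\lambda=cv_0$. Let $g$ be smooth and supported in $\{v\ge v_0/2\}$, with $\Pi g=0$ and $\|g\|_{C^4}\le1$. Then, for all $s,t\ge0$ and all $j,k$, setting $h=(1-\Pi)Y_kP_sg$,
\begin{align*}
\|P_tg\|_0+\|Y_jP_tg\|_0+\|\Pi Y_jP_tg\|_{C^1}&\le Cv_0^{-1}e^{-\lambda t},\\
\|P_th\|_0+\|Y_jP_th\|_0&\le Cv_0^{-2}e^{-\lambda(s+t)}.
\end{align*}
\end{proposition}

\begin{proof}
Suppose first that $g$ is supported in $\{|r|\le1\}$. Then $\|P_tg\|_3\le Ce^{-ct}$ for all $t\ge0$, by Lemma \ref{lem:decay} if $t\ge T_1$ and trivially otherwise. By \eqref{eq:basic}, the terms of the first line are $O(e^{-ct})$, and $\|h\|_2\le Ce^{-cs}$. For $t\ge T_1$, Lemma \ref{lem:decay} gives $\|P_th\|_1\le Ce^{-c(s+t)}$. For $t\le T_1$ the same bound follows from
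\[
P_th=(\phi_t^*Y_k)P_{t+s}g-\Pi Y_kP_sg .
\]
This controls the second line.

In general, decompose $g$ with a partition of unity $\vartheta(r-i)$, $i\in\mathbb Z$, where $\supp\vartheta\subset[-1,1]$. Each piece is killed by $\Pi$, none of our operators enlarges the support in $r$, and a disc meets a bounded number of pieces. Scaling the $i$-th piece to $\{|r|\le1\}$ multiplies times by $e^i$ and each $Y_j$ by $e^{-i}$. Since only pieces with $e^i\ge v_0/(2e)$ occur, the claim follows.
\end{proof}

\subsection{Linear response along the coupled dynamics}\label{sec:response}\ \\
From now on $v_0=\eps^\beta$ for a small $\beta>0$, and $\lambda=cv_0$ is as in Proposition \ref{prop:decay}. We write $x\lesssim y$ if $x\le Cv_0^{-n}y$, where $n$ is an absolute integer and $C$ is independent of $\eps$ and $t$, and uniform for bounded $a(0)$. The constant $C$ may depend on $\beta$, but $n$ may not. Let $n_0$ bound the finitely many exponents that occur below. Given $\kappa$, which we may take smaller than $1/2$, we set $\beta=\kappa/(n_0+2)$. Then $x\lesssim y$ implies $x\le C\eps^{-\kappa}v_0^2y$. We always assume that $\eps$ is small.

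Fix $v_1>0$ with $\supp f_0\subset\{v\ge v_1\}$. Call a time $T$ \emph{regular} if every trajectory of $\Phi_t$ starting in $\{v\ge v_1\}$ stays in $\{v\ge v_0\}$ for $0\le t\le T$.

\begin{lemma}\label{lem:apriori}
If $t$ is regular, then $|\la f_t,g\ra|\le C\|g\|_0$ for all smooth $g$.
\end{lemma}

\begin{proof}
For $t\le T_0/v_1$ the function $f_t$ is bounded in $C^4$ and supported in a fixed compact subset of $\cP$, so Lemma \ref{lem:discs}(a) applies directly. For larger $t$ write $\la f_t,g\ra=\la f_0,g\circ\Phi_t\ra$. By Lemma \ref{lem:discs}(a) and (b), it suffices to show that $\Phi_t$ is admissible on the discs in $\{v\ge v_1\}$.

Take a trajectory starting there, with speed $v(\cdot)$. Set $t_0=0$. If $v(t_i)(t-t_i)>3T_0$, let $t_{i+1}=t_i+T_0/v(t_i)$. Otherwise let $t_{i+1}=t$ and stop. After scaling, the evolution from $t_i$ to $t_{i+1}$ near the trajectory is generated, for a time at most $3T_0$, by a vector field which is $O(\eps v_0^{-2})$-close to $X$ in $C^{11}$. Hence it is $\delta_*$-close to the free evolution, and $v(t_{i+1})\ge v(t_i)/2$. The latter inequality shows that the last interval also satisfies $v(t_i)(t_{i+1}-t_i)\ge T_0$. So all these maps are steps.
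\end{proof}

Let $\iota=0$ if $f_0$ is a function of $E$, and $\iota=1$ otherwise. Define
\[
\begin{split}
&m(t)=\max_{0\le t'\le t}e^{-\lambda(t-t')/2}|a(t')|,\\
&\delta_1(t)=\iota e^{-\lambda t/2}+\eps m(t),\qquad\delta_2(t)=(\eps+e^{-\lambda t/2})\,\delta_1(t).
\end{split}
\]
Note that $m(t-s)\le e^{\lambda s/2}m(t)$, and likewise for $\delta_1$. Also, if $t$ is regular and $u$ is a function of $r$, then $Xu=0$ gives
\begin{equation}\label{eq:mudot}
\frac d{dt}\la\mu_t,u\ra=\eps\sum_j\tilde q_j\la f_t,Y_ju\ra,\qquad\Big|\frac d{dt}\la\mu_t,u\ra\Big|\lesssim\eps|\tilde q(t)|\,\|u\|_{C^1(\{v\ge v_0\})}.
\end{equation}

\begin{lemma}\label{lem:response}
Let $t$ be regular. Let $g$ be smooth and real, with $\Pi g=0$ and $\|g\|_{C^4(\{v\ge v_0/2\})}\le1$. Then
\begin{equation}\label{eq:first}
|\la f_t,g\ra|+|\rho(t)|\lesssim\delta_1(t),\qquad|\dot a(t)|\lesssim\eps\delta_1(t),
\end{equation}
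and
\begin{equation}\label{eq:second}
\Big|\la f_t,g\ra-2\eps\re\sum_ka_k(t)e^{-i\omega_kt}\int_0^\infty e^{i\omega_ks}\la\mu_t,\Pi Y_kP_sg\ra\,ds\Big|\lesssim\delta_2(t).
\end{equation}
\end{lemma}

\begin{proof}
Multiply $g$ by a cutoff in $r$ that equals $1$ for $v\ge3v_0/4$ and $0$ for $v\le v_0/2$. This changes none of the pairings, and now Proposition \ref{prop:decay} applies. Differentiating $\la f_{t-s},P_sg\ra$ in $s$ gives Duhamel's formula
\begin{equation}\label{eq:duhamel}
\la f_t,g\ra=\la f_0,P_tg\ra+\eps\sum_k\int_0^t\tilde q_k(t-s)\,\la f_{t-s},Y_kP_sg\ra\,ds .
\end{equation}
The first term vanishes if $\iota=0$. By Lemma \ref{lem:apriori} and Proposition \ref{prop:decay},
\begin{equation}\label{eq:crude}
|\la f_t,g\ra|\lesssim\iota e^{-\lambda t}+\eps\int_0^te^{-\lambda s}|\tilde q(t-s)|\,ds\lesssim\delta_1(t)+\eps^2\rho^*(t),
\end{equation}
where $\rho^*(t)=\max_{t'\le t}e^{-\lambda(t-t')/2}|\rho(t')|$. Applying this to $g=\psi_j$ at all times $t'\le t$ yields $\rho^*\lesssim\delta_1+\eps^2\rho^*$, so $\rho^*\lesssim\delta_1$. Together with \eqref{eq:adot}, this proves \eqref{eq:first}.

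Now repeat \eqref{eq:duhamel} and \eqref{eq:crude} at time $t-s$ with $(1-\Pi)Y_kP_sg$ in place of $g$. The second line of Proposition \ref{prop:decay} gives
\[
|\la f_{t-s},(1-\Pi)Y_kP_sg\ra|\lesssim e^{-\lambda s}\delta_1(t-s)\le e^{-\lambda s/2}\delta_1(t).
\]
So in \eqref{eq:duhamel} we may replace $\la f_{t-s},Y_kP_sg\ra$ by $\la\mu_{t-s},\Pi Y_kP_sg\ra$, at a cost $\lesssim\eps\delta_1(t)$. Recalling that $\|\Pi Y_kP_sg\|_{C^1}\lesssim e^{-\lambda s}$, we make four more changes.
\begin{itemize}
\item We replace $\tilde q_k$ by $q_k$. By \eqref{eq:first} the cost is $\lesssim\eps^2\delta_1(t)$.
\item We replace $\mu_{t-s}$ by $\mu_t$. By \eqref{eq:mudot} the pairing changes by $\lesssim\eps se^{-\lambda s}$, so the cost is $\lesssim\eps^2m(t)\le\eps\delta_1(t)$.
\item In $q_k(t-s)$ we replace $a_k(t-s)$ by $a_k(t)$. They differ by $\lesssim\eps se^{\lambda s/2}\delta_1(t)$, so the cost is $\lesssim\eps^2\delta_1(t)$.
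\item We drop $\la f_0,P_tg\ra$ and extend the integral to infinity. The cost is $\lesssim(\iota+\eps|a(t)|)e^{-\lambda t}\le e^{-\lambda t/2}\delta_1(t)$.
\end{itemize}
The result is \eqref{eq:second}.
\end{proof}

We compute the response in the two cases we need. The field $Y_k$ preserves the Liouville measure and $Y_kE=-X\psi_k$. Integrating by parts against functions of $E$ gives
\[
\Pi(Y_kh)=-\Div\Pi(h\,X\psi_k).
\]
Also $\Pi(\psi_kP_s\psi_j)=\cC_{jk}(vs)$, and $Y_ju=-\partial_Eu\,X\psi_j$ for a function $u$ of $E$. As $X$ is skew-symmetric on each energy level, it follows that
\[
\Pi Y_kP_s\psi_j=\Div\big(\partial_s[\cC_{jk}(vs)]\big),\qquad\Pi Y_kP_sY_ju=-\Div\big(\partial_s^2[\cC_{jk}(vs)]\,\partial_Eu\big).
\]
Since $\cC'(0)=0$, we conclude that
\begin{equation}\label{eq:kernels}
\begin{split}
\int_0^\infty e^{i\omega s}\,\Pi Y_kP_s\psi_j\,ds&=\Div K_{jk}(\omega,\cdot),\\
\int_0^\infty e^{i\omega s}\,\Pi Y_kP_sY_ju\,ds&=i\omega\Div\big(K_{jk}(\omega,\cdot)\,\partial_Eu\big).
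\end{split}
\end{equation}

\subsection{Regularity of all times and averaging}\ \\
The next proposition says that the true solution nearly solves \eqref{eq:QL}. Its hypothesis bounds the integral of the amplitude, and not the length of the time interval.

\begin{proposition}\label{prop:avg}
Let $R>0$ and let $\eps$ be small, depending on $R$. Suppose that $\eps^2\int_0^Tm\,dt\le R$. Then $T$ is regular, and the following holds for $t\le T$, with constants depending on $R$ but not on $T$.
\begin{itemize}
\item[(a)] There is a $C^1$ function $b$ with $|b-a|\le C\eps^2|a|$ and
\[
|\dot b-\eps^2A(\mu_t)b|\lesssim\eps\delta_2(t).
\]
\item[(b)] Let $u_t\in C_b^\infty(\RR)$ be a $C^1$ family with $\|u_t\|_{C^5}\le1$ and $\|\partial_tu_t\|_{C^2}\le\eps$. Then
\[
\Big|\la\mu_t,u_t\ra-\la\mu_0,u_0\ra-\int_0^t\la\mu_{t'},\partial_{t'}u_{t'}+\eps^2L_{a(t')}u_{t'}\ra\,dt'\Big|\lesssim\eps .
\]
\end{itemize}
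\end{proposition}

\begin{proof}
Since $\delta_1$ is bounded, the hypothesis gives
\begin{equation}\label{eq:integrals}
\eps\int_0^T\delta_1\,dt\lesssim1,\qquad\int_0^T\delta_2\,dt\lesssim1 .
\end{equation}
Let $T'$ be the largest regular time in $[0,T]$. Suppose that a trajectory from $\{v\ge v_1\}$ reaches speed $2v_0$ by time $T'$. Then on some subinterval of $[0,T']$ its speed goes from $3v_0$ to $2v_0$ without exceeding $3v_0$. Take the function $J$ of Lemma \ref{lem:slow}, with $k$ so large that $\beta(k-1)\ge2$. By \eqref{eq:first}, on this subinterval $|\frac d{dt}J|\lesssim\eps^2\delta_1$. As $|J-E|\le C\eps$, \eqref{eq:integrals} gives $v_0^2\lesssim\eps$, which is false for small $\eps$. So all these trajectories have speed at least $2v_0$ at time $T'$. Since $|\dot v|\le C\eps$, this forces $T'=T$.

(a) Insert \eqref{eq:second} and \eqref{eq:kernels}, with $g=\psi_j$, in \eqref{eq:adot}. Up to an error $\lesssim\eps\delta_2$ we get
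\[
\dot a=\eps^2A(\mu_t)a+\eps^2\sum_{\Omega\ne0}e^{i\Omega t}c_\Omega(t).
\]
Here $\Omega$ runs over the nonzero numbers $\omega_j\pm\omega_k$, and $c_\Omega$ is linear in $(a,\bar a)$. Its coefficients are pairings of $\mu_t$ with fixed functions in $C_b^\infty$, by Lemma \ref{lem:coeff}. Thus $|c_\Omega|\le C|a|$, and $|\dot c_\Omega|\lesssim\delta_1$ by \eqref{eq:mudot} and \eqref{eq:first}. Since $\eps^2\delta_1\le\eps\delta_2$, the function $b=a-\eps^2\sum_\Omega(i\Omega)^{-1}e^{i\Omega t}c_\Omega$ has the required properties.

(b) We may take $u_t$ real. In the identity \eqref{eq:mudot} replace $\tilde q_j$ by $q_j$, at a cost $\lesssim\eps^2\delta_1$. Then apply \eqref{eq:second} and \eqref{eq:kernels} with $g=Y_ju_t$, at a cost $\lesssim\eps\delta_2$. By \eqref{eq:integrals} both errors have integral $\lesssim\eps$. What remains of $\frac d{dt}\la\mu_t,u_t\ra-\la\mu_t,\partial_tu_t\ra$ is
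\[
2\eps^2\sum_{j,k}q_j\re\Big(i\omega_ka_ke^{-i\omega_kt}\big\la\mu_t,\Div(K_{jk}(\omega_k,\cdot)\partial_Eu_t)\big\ra\Big).
\]
Since $K$ is symmetric, \eqref{eq:KS} gives $2\re\sum_{\omega_j=\omega_k}i\omega_k\bar a_ja_kK_{jk}=\cD_a$. So the terms of zero frequency add up to $\eps^2\la\mu_t,L_au_t\ra$. Each other term has the form $\eps^2e^{i\Omega t}c(t)$ with $\Omega\neq0$, $|c|\lesssim1$ and $|\dot c|\lesssim|\dot a|+\eps|a|\lesssim\delta_1$. An integration by parts and \eqref{eq:integrals} show that its integral is $\lesssim\eps$.
\end{proof}

\begin{lemma}\label{lem:relax}
Suppose that Proposition \ref{prop:avg} applies for all $T$, and that $|a(t)|\le C'e^{-\gamma't}$ with $0<\gamma'\le\lambda/2$. Then there are a bounded probability density $F_\infty(E)$ and a constant $C''$ such that $|\la f_t-F_\infty,g\ra|\le C''e^{-\gamma't}\|g\|_{C^4}$.
\end{lemma}

\begin{proof}
Here constants may depend on the solution. The functions $m$, $\delta_1$ and $\tilde q$ are $O(e^{-\gamma't})$. The force is therefore integrable in time, and all the $\mu_t$ are supported in one compact subset of $\{v\ge v_0\}$. By \eqref{eq:mudot}, they converge at rate $e^{-\gamma't}$ in the dual of $C^1$. The limit is a probability measure with a density $F_\infty\le\|f_0\|_\infty$. Finally, \eqref{eq:first} bounds $\la f_t,g-\Pi g\ra$.
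\end{proof}

\subsection{Convergence to the quasilinear solution}\ \\
One argument covers both the finite and the infinite time interval.

\begin{proof}[\bf Proof of Theorems \ref{thm:limit} and \ref{thm:global}]
The matrices $A(\nu)$ are uniformly bounded. So, if $\tau_*<\infty$, then \eqref{eq:damped} holds on $[0,\tau_*]$ with $\gamma=1$ and some $C_0$. In both theorems we may thus assume \eqref{eq:damped} up to $\tau_*$. In particular $|\alpha_\tau|\le Ce^{-2\gamma\tau}$. Put $\eta=\eps^{1-\kappa}$ and, with $\tau=\eps^2t$,
\[
x(\tau)=e^{\gamma\tau}|a(t)-\alpha_\tau|,\qquad y(\tau)=\|\mu_t-\nu_\tau\| .
\]
We work on the maximal initial interval on which $x\le1$. There $|a(t)|\le m(t)\le Ce^{-\gamma\tau}$, because $\gamma\eps^2\le\lambda/2$. Hence Proposition \ref{prop:avg} applies with a fixed $R$, and
\begin{equation}\label{eq:delta2}
\delta_2(t)\le C\big(e^{-\lambda t/2}+\eps^2e^{-\gamma\eps^2t}\big).
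\end{equation}

Fix $\tau$ and $u$ with $\|u\|_{C^5}\le1$. Let $u_{\tau'}$ solve $\partial_{\tau'}u_{\tau'}+L_{\alpha_{\tau'}}u_{\tau'}=0$ with $u_\tau=u$. Since $\int|\alpha|^2$ is bounded, Lemma \ref{lem:ql} gives $\|u_{\tau'}\|_{C^5}\le C$. Also $\la\nu_\tau,u\ra=\la\mu_0,u_0\ra$. Apply Proposition \ref{prop:avg}(b) to a fixed multiple of this family. As $\|(L_a-L_\alpha)u_{\tau'}\|_\infty\le C(|a|+|\alpha|)|a-\alpha|$, we obtain
\begin{equation}\label{eq:y}
y(\tau)\le C\eta+C\int_0^\tau e^{-2\gamma\tau'}x(\tau')\,d\tau' .
\end{equation}

By Proposition \ref{prop:avg}(a),
\[
\Big|\frac d{dt}(b-\alpha_{\eps^2t})-\eps^2A(\nu_\tau)(b-\alpha_{\eps^2t})\Big|\le C\eps^2e^{-\gamma\tau}y(\tau)+C\eps^{1-\kappa}v_0^2\,\delta_2(t).
\]
Variation of constants, with \eqref{eq:damped}, \eqref{eq:delta2} and $|b-a|\le C\eps^2|a|$, gives
\[
x(\tau)\le C\eta+C\int_0^\tau e^{-\gamma(\tau-\tau')}y(\tau')\,d\tau'\le C\eta+C\int_0^\tau e^{-2\gamma\tau'}x(\tau')\,d\tau',
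\]
where the second inequality uses \eqref{eq:y}. The last kernel is integrable, so Gronwall's lemma and \eqref{eq:y} yield $x+y\le C\eta$. For small $\eps$ the maximal interval therefore extends to $\tau_*$, and \eqref{eq:main1} is proved.

For \eqref{eq:main2}, apply \eqref{eq:duhamel} to $g-\Pi g$. The integral term is $\lesssim\eps\|g\|_{C^4}$. The first term is $O(e^{-t/C})\|g\|_{C^1}$ by \eqref{eq:mix}, because $f_0$ has compact support in $\cP$. The contribution of $\Pi g$ is controlled by \eqref{eq:main1}. If $\tau_*=\infty$, we have shown that $|a(t)|\le Ce^{-\gamma\eps^2t}$, and Lemma \ref{lem:relax} gives the last claim of Theorem \ref{thm:global}.
\end{proof}

\subsection{Saturation of the instability}\ \\
Let $N=1$, so that $L_\alpha=\omega^2|\alpha|^2L$. By uniqueness and conservation of energy (Lemma \ref{lem:ql}), the solution of \eqref{eq:QL} is $\nu_\tau=\nu^{s(\tau)}$, where
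\begin{equation}\label{eq:sode}
2\frac{ds}{d\tau}=2\omega^2|\alpha_\tau|^2=I(0)-G(s),\qquad s(0)=0 .
\end{equation}

\begin{lemma}\label{lem:G}
If $\mu_0(\{E>E_*\})>0$, then $\sup G=\infty$.
\end{lemma}

\begin{proof}
Taking $I(0)$ large in \eqref{eq:sode}, we can reach any given $s$. So \eqref{eq:density} holds for every $\nu^s$.

Next, $\nu^s(\{E>E_*\})$ is constant in $s$. This is clear if $E_*=0$. Otherwise $S$ vanishes at least to second order at $E_*$. Take $u=\vartheta((E-E_*)/\theta)$, where $\vartheta$ is smooth, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Then $Lu$ is bounded uniformly in small $\theta$ and supported in an interval of length $\theta$. Thus $\la\nu^s,Lu\ra=O(\theta)$, and we let $\theta\to0$.

Suppose that $G$ is bounded above. By this and the density bound, the averages $s^{-1}\int_0^s\nu^{s'}ds'$ are tight on $\{E>0\}$. A limit point as $s\to\infty$ has a bounded density $F$, charges $\{E>E_*\}$, and satisfies $\sigma S\,\partial_EF=\text{const}$ on $(E_*,\infty)$. The function $1/(\sigma S)$ is not integrable near $E_*$; if $E_*=0$, this is because $S$ vanishes there to infinite order. As $F$ is bounded, the constant is zero. So $F$ is a positive constant on $(E_*,\infty)$, which is impossible for a probability density.
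\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm:sat}]
(i) By Sard's theorem, almost every $I(0)>0$ is a regular value of $G$. By Lemma \ref{lem:G} and \eqref{eq:sode}, $s(\tau)$ increases to the first point where $G=I(0)$, and $G'>0$ there. By \eqref{eq:Gprime} the solution is damped.

(ii) Here $\iota=0$. Fix $\theta\in(0,s_*)$ and $c>0$ such that
\[
-G(s)\ge cs\ \text{ on }[0,s_*-\theta],\qquad G'\ge c\ \text{ on }[s_*-\theta,s_*+\theta].
\]
We now use the clock of the true solution, $s(t)=\frac{\eps^2}2\int_0^tI$. Let $R$ be a constant to be chosen, and let $T$ be the supremum of the times $t$ such that $\eps^2\int_0^tm\le R$ and $s(t)\le s_*+\theta$. We work up to time $T$, where Proposition \ref{prop:avg} applies. Let $\eta=\eps^{1-\kappa}$.

By \eqref{eq:first}, $|\dot a|\lesssim\eps^2m$. As long as $m\le2|a|$, this gives $|\dot a|\le\lambda|a|/8$. Then $e^{\lambda t/2}|a|$ increases, which means that $m=|a|$. By continuity, $m=|a|$ throughout. Also $I(t)\le I(0)e^{\lambda t/4}$.

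Apply Proposition \ref{prop:avg}(b) to $u_{t'}=e^{(s(t)-s(t'))L}u$, which is given by Lemma \ref{lem:ql}. The integrand vanishes, so
\begin{equation}\label{eq:clock}
\|\mu_t-\nu^{s(t)}\|\le C\eta .
\end{equation}
Set $\tilde I=2\omega^2|b|^2=(1+O(\eps^2))I$. Proposition \ref{prop:avg}(a), \eqref{eq:Gprime} and \eqref{eq:clock} give
\begin{equation}\label{eq:Idot}
\frac{d\tilde I}{dt}=-\dot s\,\Big(G'(s)+O\big(\eta+\eps^{-\kappa}e^{-\lambda t/2}\big)\Big).
\end{equation}
Since $\int\dot s\,\eps^{-\kappa}e^{-\lambda t/2}dt\le C\eps^{2-\kappa}\lambda^{-1}I(0)\le C\eta I(0)$, integration yields
\begin{equation}\label{eq:balance}
\tilde I=I(0)-G(s)+O\big(\eta\,(s+I(0))\big).
\end{equation}
The implied constants may depend on $R$. Once $\eps$ is small in terms of $R$, the constants $C_1$ below do not.

While $s\le s_*-\theta$, \eqref{eq:balance} gives $I\ge(I(0)+cs)/2$. So this phase ends in finite time, and during it
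\[
\eps^2\int|a|\,dt=\int\frac{ds}{\omega^2|a|}\le C_1\int_0^{s_*}\frac{ds}{\sqrt s}.
\]
After the time $t_1$ at which $s=s_*-\theta$, \eqref{eq:Idot} gives $\tilde I(t)\le2\tilde I(t_1)e^{-c\eps^2(t-t_1)/4}$. As $a$ is bounded, this phase contributes at most $C_1$ to $\eps^2\int|a|\,dt$. Choose $R$ larger than the sum of the two contributions. Finally, $s$ cannot reach $s_*+\theta$ if $\eps$ and $I(0)$ are small, since \eqref{eq:balance} would give $\tilde I<0$. Hence $T=\infty$.

It follows that $a$ decays exponentially, and $f_t$ converges by Lemma \ref{lem:relax}. Letting $t\to\infty$ in \eqref{eq:balance} gives $|G(s(\infty))|\le C(\eta+I(0))$, and so $|s(\infty)-s_*|\le C(\eta+I(0))$. Both $G$ and $s\mapsto\nu^s$ are Lipschitz. The estimate in (ii) now follows from \eqref{eq:clock} and \eqref{eq:balance}.

(iii) We have $G'(s)=\la\mu_0,e^{sL}\Div S\ra$, and $e^{sL}$ does not increase the supremum norm. So $G'$ depends continuously on $\mu_0$ in total variation, uniformly in $s$. This proves openness. For density, note that $L$ is symmetric with respect to $\sigma\,dE$, whence
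\[
|\la\nu^\theta-\nu^0,u\ra|=\Big|\int_0^\theta\la Lf_0,e^{sL}u\ra\,ds\Big|\le\theta\|Lf_0\|_{L^1}\|u\|_\infty .
\]
Replacing $\mu_0$ by $\nu^\theta$ replaces $G$ by $G(\theta+\cdot)-G(\theta)$. As $G'(0)<0$, the number $G(\theta)$ is a regular value of $G$ for almost every small $\theta$. For such $\theta$ the new function has negative derivative at $0$ and positive derivative at its first positive zero. It remains to approximate the density of $\nu^\theta$ in $L^1$ by smooth compactly supported ones.
\end{proof}

\appendix
\section{Evolution of discs}\label{app:discs}
The arguments here are of a standard kind, see \cite{Do04,GL}. By \eqref{eq:ph} we can fix $T_0$ so that, for $vt\ge T_0$, both $\|(D\phi_t|_{\EE^u})^{-1}\|$ and its product with $\|D\phi_t|_{\EE^{cs}}\|$ are at most $1/40$.

\begin{lemma}\label{lem:step}
If $\varrho$ and $\delta_*$ are small, the following holds. Let $W$ be a disc, $p\in W(3/4)$ and $\Phi$ a step at $p$. Then $\Phi(W)$ contains a disc $W'$ centred at $\Phi(p)$. In coordinates, the map $h=\Phi^{-1}:W'\to W$ satisfies $\|D^lh\|\le1/10$ for $1\le l\le10$, and $|\det Dh|\ge c>0$.
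\end{lemma}

\begin{proof}
By scaling we may assume $r(p)=0$. Let $p_0$ be the centre of $W$ and $p=\Psi_{p_0}(x_0,\chi(x_0))$. On $\{|x|,|y|\le2\}$, the derivatives of order $2,\dots,10$ of $\Psi_{\Phi(p)}^{-1}\circ\Phi\circ\Psi_{p_0}$ are $O(\varrho)$. The splitting is uniformly continuous and $\phi_t$-invariant. Hence, as $\varrho,\delta_*\to0$, this map is uniformly $o(1)$-close in $C^{10}$ to an affine map
\[
(x,y)\mapsto\big(B_u(x-x_0),\,B_{cs}(y-\chi(x_0))\big),
\]
where $B_u,B_{cs}$ are bounded, $\|B_u^{-1}\|\le1/20$ and $\|B_{cs}\|\|B_u^{-1}\|\le1/20$. By the inverse function theorem, the image of $W$ contains the graph of a function $\chi'$ over the unit ball, with $\chi'(0)=0$. The maps $h$ and $\chi'$ are $o(1)$-close in $C^{10}$ to $x_0+B_u^{-1}x'$ and $B_{cs}(\chi(x_0+B_u^{-1}x')-\chi(x_0))$. The derivatives of these two maps are at most $1/20$.
\end{proof}

We also take $\varrho$ so small that discs have diameter less than $1/2$ and are uniformly transversal to $\EE^{cs}$.

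\begin{proof}[\bf Proof of Lemma \ref{lem:discs}]
(a) Let $p\in\Sigma\times\{r\}$. For small $y\in\EE_p^{cs}$ tangent to $\Sigma$, the leaf $\{\Psi_p(x,y):|x|<2\}$ contains a disc centred at $\Psi_p(0,y)$, by continuity of the splitting. These leaves foliate smoothly a neighbourhood of $p$ in $\Sigma\times\{r\}$. The claim follows from a finite partition of unity and Fubini's theorem. It is uniform in $r$ by translation invariance.

(b) Let $p\in\supp\zeta$. Iterating Lemma \ref{lem:step} along the steps of $p$ gives discs $W^0=W,W^1,\dots,W^n$ and maps $h_j:W^j\to W^{j-1}$. The last disc is centred at $\Phi(p)$ and is open in $\Phi(W)$. Put $H_j=h_j\circ\dots\circ h_n$. We claim that
\begin{equation}\label{eq:H}
\|D^lH_j\|\le C\,10^{-(n-j)},\qquad1\le l\le10 .
\end{equation}
This is clear for $l=1$. If it holds for lower orders, the chain rule gives $\|D^lH_j\|\le\frac1{10}\|D^lH_{j+1}\|+C\,10^{-2(n-j)}$, and the claim follows.

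Let $\mathcal J$ be the Jacobian of $\Phi^{-1}:\Phi(W)\to W$. On $W^n$, up to the logarithms of two volume densities, $\log\mathcal J$ is $\sum_j\log|\det Dh_j|\circ H_{j+1}$. By \eqref{eq:H} its derivatives of order $1,\dots,4$ are bounded independently of $n$. Therefore $\mathcal J\ge\mathcal J(\Phi(p))/C$ on $W^n$, and
\begin{equation}\label{eq:dist}
\|\mathcal J\cdot\zeta\circ\Phi^{-1}\|_{C^q(W^n)}\le C\mathcal J(\Phi(p))\,\|\zeta\|_{C^q}.
\end{equation}

We use the intrinsic distance of $\Phi(W)$. Discs have uniformly bounded geometry. So there is $b\in(0,1/2)$ such that, for discs $W',W''\subset\Phi(W)$, the set $W''(b)$ is contained in $W'$ whenever it meets $W'(b)$. There is also $\ell>0$ such that $W'(b/2)$ contains the ball of radius $\ell$ around its centre.

Take a maximal $\ell$-separated set $\{p_i\}$ in $\Phi(\supp\zeta)$, and let $W_i$ be the disc centred at $p_i$ constructed above. The balls of radius $\ell/2$ around the $p_i$ are disjoint and have volume bounded below. Hence each $W_i(b)$ meets a bounded number of the others, and $\sum_i\mathcal J(p_i)\le C\operatorname{vol}(W)\le C$.

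Let $\vartheta_i$ be a fixed bump function of the coordinate $x$ of $W_i$, equal to $1$ on $W_i(b/2)$ and supported in $W_i(b)$. The functions $\eta_i=\vartheta_i\prod_{j<i}(1-\vartheta_j)$ are bounded in $C^4(W_i)$ and add up to $1$ on $\Phi(\supp\zeta)$. By \eqref{eq:dist}, the functions $\zeta_i=\eta_i\,\mathcal J\cdot\zeta\circ\Phi^{-1}$ have the required properties.

(c) The derivative of the $j$-th step acts on normal components by a matrix function $B_j$ on $W^j$, bounded in $C^4$. On $W^n$, the normal component of $(\phi_t)_*Z$ is the product of the $n$ matrices $B_j\circ H_{j+1}$, applied to the normal component of $Z$ composed with $H_1$. By \eqref{eq:H}, each of these $n+1$ factors is bounded in $C^4$.

A product of consecutive matrices is the action of some $D\phi_{t'}$, $t'\le t$, on the quotient of $T\cP$ by the tangent space of a disc. As $\EE^{cs}$ is an invariant and uniformly transversal complement, \eqref{eq:ph} bounds this product by $C(1+t)$. A derivative of order at most $4$ of the full product is a sum of at most $(n+1)^4$ terms. Each has at most four differentiated factors and five undifferentiated blocks. Since $n\le Ct$, the claim follows.
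\end{proof}

\section{An adiabatic invariant for slow particles}\label{app:slow}
A slow particle sees a rapidly oscillating force. We perform two steps of classical averaging (see, e.g., \cite{Ne}), keeping track of the order of vanishing at $v=0$.

\begin{lemma}\label{lem:slow}
For each $k\ge2$ there are a smooth function $J(t,a,x,\xi)$ and $C>0$ such that $|J-E|\le C\eps$ on $\{v\le1\}$ and, along the trajectories of \eqref{eq:system} in this region,
\[
\Big|\frac d{dt}J\Big|\le C\big(\eps|a|v^{k-1}+\eps^3|a|+\eps|\dot a|+\eps^2|\rho|\big).
\]
\end{lemma}

\begin{proof}
Treat $a$ as a parameter. We work with trigonometric polynomials in $t$ whose coefficients are smooth on $T^*M$ and polynomial in $(a,\bar a)$. Let $\av$ denote the mean in $t$, and let $O_l$ denote any such function that vanishes to order $l$ at $\xi=0$.

In coordinates $X=O(\xi)\partial_x+O(\xi^2)\partial_\xi$, so $X$ maps $O_l$ to $O_{l+1}$. For $\Omega\ne0$ set
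\[
\mathcal R(e^{i\Omega t}h)=e^{i\Omega t}\sum_{l=0}^{k-1}\frac{(-X)^lh}{(i\Omega)^{l+1}} .
\]
The sum telescopes, so $(\partial_t+X)\mathcal Rh=h+O_k$ whenever $\av h=0$.

Let $V=\sum_j2\re(a_je^{-i\omega_jt})\psi_j$ and $Q=\mathcal RV$, and write $Q_t=\partial_tQ$. Since $V=Q_t+XQ+O_k$, we have
\[
\{V,Q_t\}=B+O_{k-1},\qquad B=\{XQ,Q_t\}.
\]
The Jacobi identity and an integration by parts in $t$ give
\[
X\av\{Q,Q_t\}=\av\{XQ,Q_t\}-\av\{Q_t,XQ\}=2\av B .
\]
Therefore $Q'=\mathcal R(B-\av B)+\frac12\av\{Q,Q_t\}$ satisfies $(\partial_t+X)Q'=\{V,Q_t\}+O_{k-1}$. Define
\[
J=E+\eps V-\eps Q_t+\eps^2Q' .
\]
Then
\[
\big(\partial_t+X+\eps\{V,\cdot\}\big)J=\eps\,O_k+\eps^2O_{k-1}+\eps^3\{V,Q'\},
\]
and every term on the right contains a factor of $a$ or $\bar a$. Along \eqref{eq:system}, the variation of $a$ adds $O(\eps|\dot a|)$, and the difference between $\tilde q$ and $q$ adds $O(\eps^2|\rho|)$.
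\end{proof}

\section{Some properties of the limit equations}\label{app:ql}
\begin{lemma}\label{lem:coeff}
For $\omega>0$, the entries of $\Div K(\omega,\cdot)$ and of $v^{-n}S(\omega,\cdot)$, $n\ge0$, belong to $C_b^\infty(\RR)$. In particular $L_\alpha=D_\alpha\partial_r^2+B_\alpha\partial_r$, where $D_\alpha\ge0$ and $B_\alpha$ are Hermitian forms in $\alpha$ with coefficients in $C_b^\infty(\RR)$.
\end{lemma}

\begin{proof}
Let $y=\omega/v$, so that $\partial_r=-y\partial_y$. The claim on $S=\omega^{-1}y\,\widehat\cC(y)$ holds because $\widehat\cC$ is a Schwartz function. If $h$ is a Schwartz function with $h(0)=0$, two integrations by parts show that $y^2\int_0^\infty e^{iys}h(s)\,ds$ is bounded. Applying $y\partial_y$ to the integral replaces $h$ by $-(sh)'$, which is of the same kind. Since $\cC'(0)=0$ and $\Div K=\omega^{-2}y^2(d-2-y\partial_y)K$, the claim on $K$ follows.
\end{proof}

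\begin{lemma}\label{lem:ql}
Let $\tau\mapsto\alpha_\tau$ be continuous.
\begin{itemize}
\item[(a)] For $u\in C_b^\infty(\RR)$, the problem $\partial_\tau u_\tau+L_{\alpha_\tau}u_\tau=0$, $u_{\tau_1}=u$, has a solution on $[0,\tau_1]$ with $\|u_\tau\|_\infty\le\|u\|_\infty$ and
\[
\|u_\tau\|_{C^k}\le C_k\exp\Big(C_k\int_\tau^{\tau_1}|\alpha|^2\Big)\|u\|_{C^k}\qquad\text{for all }k .
\]
\item[(b)] The second equation of \eqref{eq:QL} has a unique solution in probability measures. If $\la\nu_0,E\ra<\infty$, then $\frac d{d\tau}\la\nu_\tau,E\ra=\la\nu_\tau,\Div\cD_{\alpha_\tau}\ra$.
\end{itemize}
Moreover, the system \eqref{eq:QL} has a unique global solution, and this solution conserves $\la\nu_\tau,E\ra+\sum_j2\omega_j^2|\alpha_{\tau,j}|^2$.
\end{lemma}

\begin{proof}
(a) This is the one-dimensional case of Oleinik's estimate, see \cite[Section 3.2]{SV}. Add a viscosity $\theta\partial_r^2$. The $k$-th derivative of the solution satisfies an equation of the same type, with drift $B_\alpha+k\partial_rD_\alpha$ and a source bounded by $C_k|\alpha|^2\|u_\tau\|_{C^k}$. The maximum principle and Gronwall's lemma give the bounds uniformly in $\theta$, and we let $\theta\to0$ along a subsequence.

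(b) The function $\sqrt{D_\alpha}$ is Lipschitz in $r$, because $D_\alpha\ge0$ has bounded second derivative. The law of the It\^o diffusion with generator $L_{\alpha_\tau}$ is thus a solution. Any solution satisfies $\la\nu_{\tau_1},u\ra=\la\nu_0,u_0\ra$, with $u_\tau$ as in (a), which gives uniqueness. For the energy, test with $u=R\,\vartheta(E/R)$, where $\vartheta$ is smooth, concave, equal to the identity near $0$ and eventually constant. Then $L_\alpha u$ is bounded uniformly in $R\ge1$ and tends to $\Div\cD_\alpha$ as $R\to\infty$.

The same duality shows that the measures driven by two bounded paths $\alpha,\alpha'$ satisfy $\|\nu_\tau-\nu'_\tau\|\le C\int_0^\tau|\alpha-\alpha'|$ on bounded intervals. By Lemma \ref{lem:coeff}, $A(\nu)$ is bounded and Lipschitz in $\nu$. Picard iteration then gives a unique global solution of \eqref{eq:QL}. Finally, \eqref{eq:KS} gives $\frac d{d\tau}\sum_j2\omega_j^2|\alpha_{\tau,j}|^2=-\la\nu_\tau,\Div\cD_{\alpha_\tau}\ra$.
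\end{proof}

\begin{thebibliography}{99}
\bibitem{BLS} Bahsoun, W., Liverani, C., \& S\'elley, F. M. (2023). Globally coupled Anosov diffeomorphisms: statistical properties. \emph{Communications in Mathematical Physics}, 400, 1791--1822.
\bibitem{BB1} Bardos, C., \& Besse, N. (2021). Diffusion limit of the Vlasov equation in the weak turbulent regime. \emph{Journal of Mathematical Physics}, 62, 101505.
\bibitem{BB2} Bardos, C., \& Besse, N. (2020). About the derivation of the quasilinear approximation in plasma physics. arXiv:2011.08085.
\bibitem{CHR} Chaubet, Y., Han-Kwan, D., \& Rivi\`ere, G. (2024). Nonlinear chaotic Vlasov equations. arXiv:2407.04426.
\bibitem{CS} Crews, D. W., \& Shumlak, U. (2022). On the validity of quasilinear theory applied to the electron bump-on-tail instability. arXiv:2202.13528.
\bibitem{Do04} Dolgopyat, D. (2004). On differentiability of SRB states for partially hyperbolic systems. \emph{Inventiones Mathematicae}, 155, 389--449.
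\bibitem{Do05} Dolgopyat, D. (2005). Averaging and invariant measures. \emph{Moscow Mathematical Journal}, 5, 537--576.
\bibitem{DL} Dolgopyat, D., \& Liverani, C. (2011). Energy transfer in a fast-slow Hamiltonian system. \emph{Communications in Mathematical Physics}, 308, 201--225.
\bibitem{DP} Drummond, W. E., \& Pines, D. (1962). Non-linear stability of plasma oscillations. \emph{Nuclear Fusion Supplement}, 3, 1049--1057.
\bibitem{EBEZD} Escande, D. F., B\'enisti, D., Elskens, Y., Zarzoso, D., \& Doveil, F. (2018). Basic microscopic plasma physics from $N$-body mechanics. arXiv:1805.11408.
\bibitem{FE} Firpo, M.-C., \& Elskens, Y. (1998). Kinetic limit of $N$-body description of wave-particle self-consistent interaction. \emph{Journal of Statistical Physics}, 93, 193--209.
\bibitem{GL} Gou\"ezel, S., \& Liverani, C. (2006). Banach spaces adapted to Anosov systems. \emph{Ergodic Theory and Dynamical Systems}, 26, 189--217.
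\bibitem{GS} Guo, Y., \& Strauss, W. A. (1995). Nonlinear instability of double-humped equilibria. \emph{Annales de l'Institut Henri Poincar\'e C}, 12, 339--352.
\bibitem{HJ} Hodson, W., \& Jarzynski, C. (2021). Energy diffusion and absorption in chaotic systems with rapid periodic driving. arXiv:2102.13211.
\bibitem{Jar} Jarzynski, C. (1995). Thermalization of a Brownian particle via coupling to low-dimensional chaos. \emph{Physical Review Letters}, 74, 2937--2940.
\bibitem{Ke} Keller, G. (2000). An ergodic theoretic approach to mean field coupled maps. In \emph{Fractal Geometry and Stochastics II}, 183--208. Birkh\"auser.
\bibitem{KP} Kesten, H., \& Papanicolaou, G. C. (1980). A limit theorem for stochastic acceleration. \emph{Communications in Mathematical Physics}, 78, 19--63.
\bibitem{LP} Laval, G., \& Pesme, D. (1999). Controversies about quasi-linear theory. \emph{Plasma Physics and Controlled Fusion}, 41, A239--A246.
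\bibitem{Li} Liverani, C. (2004). On contact Anosov flows. \emph{Annals of Mathematics}, 159, 1275--1312.
\bibitem{MA} Marchiori, M. A., \& de Aguiar, M. A. M. (2011). Energy dissipation via coupling with a finite chaotic environment. arXiv:1103.1854.
\bibitem{MV} Mouhot, C., \& Villani, C. (2011). On Landau damping. \emph{Acta Mathematica}, 207, 29--201.
\bibitem{Ne} Neishtadt, A. I. (1984). The separation of motions in systems with rapidly rotating phase. \emph{Journal of Applied Mathematics and Mechanics}, 48, 133--139.
\bibitem{OWM} O'Neil, T. M., Winfrey, J. H., \& Malmberg, J. H. (1971). Nonlinear interaction of a small cold beam and a plasma. \emph{Physics of Fluids}, 14, 1204--1212.
\bibitem{Ott} Ott, E. (1979). Goodness of ergodic adiabatic invariants. \emph{Physical Review Letters}, 42, 1628--1631.
\bibitem{PV} Poupaud, F., \& Vasseur, A. (2003). Classical and quantum transport in random media. \emph{Journal de Math\'ematiques Pures et Appliqu\'ees}, 82, 711--748.
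\bibitem{SV} Stroock, D. W., \& Varadhan, S. R. S. (1979). \emph{Multidimensional Diffusion Processes}. Springer.
\bibitem{VVS} Vedenov, A. A., Velikhov, E. P., \& Sagdeev, R. Z. (1962). Quasilinear theory of plasma oscillations. \emph{Nuclear Fusion Supplement}, 2, 465--475.
\end{thebibliography}
\end{document}
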